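\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\d{\delta}
\def\t{\tau}
\def\w{\omega}
\def\loc{\mathrm{loc}}

\begin{document}

\title{Singularities of the two-phase Stefan problem at a center of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the singularities of weak solutions of the two-phase Stefan problem in $\R^n$ at a point where $n$ independent hyperplanes of symmetry meet. Nothing is assumed about the shape, regularity or direction of motion of the interface. When the interface first reaches such a point, the solution splits into a finite number $m$ of alternating melting and freezing fronts. These live on separate scales, and each behaves as in the one-phase problem. Every value of $m$ occurs. If the symmetry is irreducible, like that of a triangle, a tetrahedron or a cube, then the outermost front becomes round and obeys the Herrero--Vel\'azquez law.

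The main tool is a \emph{monotonicity formula} for the two-phase problem. It needs only one hyperplane of symmetry, and it gives a scale-invariant bound on a weighted perimeter of the interface.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In enthalpy form, the two-phase Stefan problem reads
\[
 e_t-\Delta u=0,\qquad e=u+\chi,
\]
where $0\le\chi\le1$, with $\chi=1$ on $\{u>0\}$ and $\chi=0$ on $\{u<0\}$. The unknown $u(t,x)$ is the temperature and $\chi$ is the fraction of liquid. We call $\{\chi=1\}$ the water and $\{\chi=0\}$ the ice. In the one-phase problem $u\ge0$, and the ice can only melt. In the two-phase problem the interface may move either way, and one point may melt and refreeze many times.

Herrero and Vel\'azquez \cite{HV} found a radial solution in which a ball of ice disappears, its radius a time $t$ before extinction being
\begin{equation}\label{eq:HV}
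 g(t)=\begin{cases}
 c_n\sqrt t\,|\log t|^{-\frac1{n-2}}(1+o(1)), & n\ge3,\\[2pt]
 \sqrt t\,\exp\big(-(1+o(1))\sqrt{|\log t|/2}\,\big), & n=2,
 \end{cases}
 \qquad c_n=\Big(\frac{2(4\pi)^{n/2}}{(n-2)^2\w_{n-1}}\Big)^{\frac1{n-2}} .
\end{equation}
Here $\w_{n-1}$ is the area of the unit sphere. Kriventsov and Weiss \cite{KW} recently proved \eqref{eq:HV} for every radial solution consisting of a ball of ice surrounded by water. They point out that no monotonicity formula is known for the two-phase problem, and raise the prospect of going beyond radial symmetry.

Once the interface is no longer a single sphere, it is not even clear what kinds of singularity to expect. Both phases might stay active at all small scales and produce a cone, or a mixture of ice and water with no limit. We settle this question at a \emph{center of symmetry}, meaning a point that lies on $n$ mirrors of the solution with independent normals. An example is the origin for a solution that is even in each coordinate. This class contains vanishing ellipsoids, pinching necks and colliding fronts. By reflection, it also covers the corner of an insulated rectangular container with arbitrary data.

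\begin{theorem}\label{thm:main}
Let $u$ be a weak solution for which the origin is a center of symmetry. Suppose that the origin lies inside the ice for $t<0$ but not for $t=0$ (assumptions (1--3) of Section \ref{sec:prelim}). Then there are an integer $m\ge1$ and, for small $r>0$, times $\t_0(r)<\dots<\t_m(r)=0$ with $\t_0(r)\to0$ as $r\to0$, such that the following hold.
\begin{enumerate}[(i)]
\item As $r\to0$, $\chi(t,r\,\cdot)\to0$ in $L^1_\loc(\R^n)$, uniformly for $-1\le t\le\t_0(r)$. Moreover $\chi(\t_j(r),r\,\cdot)$ tends to $1$ for odd $j$ and to $0$ for even $j$.
\item Let $1\le j\le m$, $r_k\to0$ and $t_k\in[\t_{j-1}(r_k),\t_j(r_k)]$. Along a subsequence,
\[
 w_k(x)=\frac{(-1)^{j-1}}{r_k^2}\int_{\t_{j-1}(r_k)}^{t_k}u(s,r_kx)\,ds
\]
converges in $C^1_\loc$ to a solution $w\ge0$ of $\Delta w=1_{\{w>0\}}$ in $\R^n$. The rescaled phase $\chi(t_k,r_k\,\cdot)$ converges in $L^1_\loc$ to $1_{\{w>0\}}$ for odd $j$ and to $1_{\{w=0\}}$ for even $j$. Either $w\equiv0$, or $w$ is a quadratic form, or $\{w=0\}$ is an ellipsoid centered at the origin or a cylinder over one.
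\item If $j<m$ and $\{w=0\}$ has positive measure, then $r_k=O(|t_k|^N)$ for every $N$.
\end{enumerate}
\end{theorem}

Thus exactly $m$ fronts cross each small scale, one after another. In particular, one of the two phases has density zero at the origin at time $0$.

We call the symmetry \emph{irreducible} if the normals of the mirrors cannot be divided into two mutually orthogonal families. In the plane, any two mirrors that are not perpendicular will do.

\begin{theorem}\label{thm:rate}
In Theorem \ref{thm:main}, suppose that the symmetry is irreducible, and exchange the two phases if $m$ is even. Then there are $r_0>0$ and a function $g$ satisfying \eqref{eq:HV} such that, as $t\searrow0$,
\[
 u(-t,x)>0\quad\text{for }(1+o(1))g(t)\le|x|\le r_0,\qquad\text{and}\qquad\fint_{B_{g(t)}}\chi(-t,x)\,dx\to0 .
\]
\end{theorem}

This contains \cite[Theorem 1.1]{KW}. The rotation group is replaced by a finite group, and the description of the singularity as a round grain of ice surrounded by water is now part of the conclusion. The inner fronts cannot be omitted from the classification, even for radial solutions.

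\begin{theorem}\label{thm:exist}
For all $n\ge2$ and $m\ge1$ there is a radial solution in the unit ball, with polynomial initial temperature and constant boundary temperature, whose interface consists of $m$ spheres that reach the origin at the same time. The integer given by Theorem \ref{thm:main} for this singularity is $m$.
\end{theorem}

By part (iii), the inner spheres in these examples vanish faster than any power of the remaining time.

We do not treat points that lie on no mirror. We also do not prove uniqueness of the limiting quadratic forms, or a rate, when the symmetry is reducible. With fewer than $n$ mirrors the method still gives something. For instance, an axisymmetric solution cannot form a cone on its axis (Corollary \ref{cor:cone}).

\subsection{Existing literature}

Existence and uniqueness of weak solutions are classical \cite{F}. Continuity of the temperature is due to Caffarelli and Evans \cite{CE}, DiBenedetto \cite{dB} and Ziemer \cite{Z}. Athanasopoulos, Caffarelli and Salsa \cite{ACS} proved that Lipschitz interfaces are regular under a nondegeneracy condition.

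Much more is known about singularities in the one-phase problem, where the time integral of $u$ solves an obstacle problem. Blow-ups were classified by Caffarelli \cite{C}, and the fine structure of the singular set was found by Figalli, Ros-Oton and Serra \cite{FRS}. A catalog of possible behaviors is given in \cite{AHV}, and formal ellipsoidal asymptotics in \cite{MKR}. Had\v zi\'c and Rapha\"el \cite{HR} constructed planar radial solutions and studied their stability. Nonradial bounds on the extinction rate were proved by Fioravanti, Ros-Oton and Torres-Latorre \cite{FRTL}, and exact ellipsoidal asymptotics appear in the preprint of Long \cite{Lo}. The obstacle formulation behind the nonradial results is lost when the ice can refreeze. For two phases, the closest earlier work is \cite{KW}.

\subsection{Ideas from the proof}

The local form of the $L^1$ contraction principle, applied to translates of a solution, says that $\partial_t|\partial_\nu e|\le\Delta|\partial_\nu u|$ for any direction $\nu$. This is the usual source of $BV$ estimates. After integration in time it becomes
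\[
 \Delta K\ge|\partial_\nu e(t)|-|\partial_\nu e(-1)|,\qquad K=\int_{-1}^t|\partial_\nu u|\,ds .
\]
If $\nu^\perp$ is a mirror, then $K$ vanishes on it. A nonnegative subharmonic function that vanishes on a hyperplane has a monotone half-ball average, as in the classical proofs of the Phragm\'en--Lindel\"of theorem. For $K$ this gives two bounds that hold up to and including the singular time:
\[
 \int_{-1}^0|\partial_\nu u|\,dt\le C|x\cdot\nu|,\qquad \int\frac{|x\cdot\nu|}{|x|^n}\,d|\partial_\nu e(t)|\le C .
\]
The second is scale invariant. With $n$ mirrors it says that, at each time, the phases are mixed on only a bounded number of dyadic scales. Subsolution properties of directional derivatives are also central for two-phase obstacle problems \cite{SUW}, where they are combined with the Alt--Caffarelli--Friedman formula.

Next we show that a phase which is in the minority over a long range of scales is screened: it delivers almost no heat, or cold, to the scales below. So at each scale melting and freezing take turns. The number of turns cannot increase as the scale decreases, and it stabilizes at $m$. Each turn is governed by the obstacle problem.

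For the rate we follow the strategy of \cite{KW}, writing the temperature as a heat potential and reducing to an ODE. We evaluate the potential at the center and not on the interface, which removes the need for any regularity of the latter. The final integration of the ODE is the one in \cite{KW}.

Section \ref{sec:prelim} collects notation and standard facts. Section \ref{sec:pde} proves the monotonicity formula and the screening estimate, and Section \ref{sec:fronts} proves Theorem \ref{thm:main}. Sections \ref{sec:potential} and \ref{sec:ode} prove Theorem \ref{thm:rate}, and Section \ref{sec:exist} proves Theorem \ref{thm:exist}. Two elementary lemmas are in the appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$. A \emph{solution} is a pair $(u,\chi)$ as in the introduction, with $u$ bounded and continuous, such that $e_t=\Delta u$ in distributions. The class of solutions is preserved by parabolic rescaling and by the \emph{exchange of phases} $(u,\chi)\mapsto(-u,1-\chi)$. Our assumptions are:
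\begin{enumerate}
\item $(u,\chi)$ is a solution on $(-2,0]\times B_1$.
\item There are linearly independent unit vectors $\nu_1,\dots,\nu_n$ such that $u$ and $\chi$ are invariant under reflection in each $\nu_i^\perp$.
\item $\chi$ vanishes a.e.\ in a neighborhood of $(t,0)$ for each $t<0$, but in no neighborhood of $(0,0)$.
\item (For Theorem \ref{thm:rate} only.) The $\nu_i$ cannot be divided into two nonempty, mutually orthogonal families.
\end{enumerate}
By (3) we have $u(0,0)=0$. We fix $R>0$ such that $\chi=0$ near $\{-1\}\times\overline B_{5R}$, so that $e(-1,\cdot)$ is smooth there. Constants may depend on the solution.

Write $u_\pm=\max\{\pm u,0\}$. These functions are continuous, and caloric where they are positive. Hence they are subcaloric, and $\nabla u\in L^2_\loc$. The \emph{heat fluxes} $\mu_\pm=\Delta u_\pm-\partial_tu_\pm$ are nonnegative measures supported in $\{u=0\}$, and $\partial_t\chi=\mu_+-\mu_-$. For $I=[a,b]$ let $\mu_\pm^I=\mu_\pm(I\times\cdot)$. Then
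\begin{equation}\label{eq:flux}
 \Delta\int_Iu_\pm\,dt=\mu^I_\pm+u_\pm(b)-u_\pm(a),\qquad\chi(b)-\chi(a)=\mu_+^I-\mu_-^I .
\end{equation}
In particular $\mu_\pm$ do not charge time slices, and $t\mapsto\chi(t)$ is continuous in $L^1_\loc$. Splitting $I$ at a time when $u>0$ near a given point, we get
\begin{equation}\label{eq:wet}
 \mu_+^I\ge1-\chi(a)\quad\text{and}\quad\mu_-^I\ge1-\chi(b)\qquad\text{on the open set }\Big\{\int_Iu_+\,dt>0\Big\}.
\end{equation}
Also, if $u\ge0$ in a cylinder and $\chi=1$ at its initial time, then $\chi$ is nondecreasing, so $\chi\equiv1$ and $u$ is caloric there. The same statements hold with the phases exchanged.

We use three known results.

\emph{Kato's inequality.} Two solutions on the same cylinder satisfy
\begin{equation}\label{eq:kato}
 \partial_t|e-\tilde e|\le\Delta|u-\tilde u|
\end{equation}
in distributions; see \cite{Car}. It also follows by uniformly parabolic approximation and uniqueness \cite{F}.

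\emph{Nondegeneracy} \cite{C}. If $p\ge0$ is continuous, $\Delta p\ge1$ in $\{p>0\}$, and $x\in\overline{\{p>0\}}$, then $\sup_{B_\rho(x)}p\ge\rho^2/2n$.

\emph{Global solutions} \cite{EFW}. Let $w\ge0$, $w\not\equiv0$, solve $\Delta w=1_{\{w>0\}}$ in $\R^n$ with at most quadratic growth. If $\{w=0\}$ has positive measure, then it is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.

Finally, we set
\[
 f(t,r)=\fint_{B_r}\chi(t,x)\,dx,\qquad\Theta(t,r)=\frac{(\mu_++\mu_-)([-1,t]\times B_r)}{|B_r|},\qquad\Theta(r)=\Theta(0,r).
\]
The total variation of $f(\cdot,r)$ on $[-1,t]$ is at most $\Theta(t,r)$. The \emph{logarithmic measure} of a set of radii is its measure with respect to $dr/r$. We write $G$ for the heat kernel.

\section{PDE estimates on the temperature and interface}\label{sec:pde}

\subsection{A monotonicity formula}

Let $\nu^\perp$ be a mirror, and write $x_\nu=x\cdot\nu$. For $0<h\le R$ and $x\in B_{4R}$, set
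\[
 D_hv(x)=\frac{v(x+h\nu)-v(x-h\nu)}{2h},\qquad K_h(t,x)=\int_{-1}^t|D_hu(s,x)|\,ds+C_0|x_\nu||x|^2,
\]
where $C_0=1+\sup_{B_{5R}}|D^2e(-1,\cdot)|$. The next theorem uses only this one mirror and the smoothness of $e(-1,\cdot)$.

\begin{theorem}\label{thm:mono}
For $t\in[-1,0]$, the quantity
\[
 Y_h(t,r)=\frac1{r^{n+1}}\int_{\partial B_r}K_h(t,x)\,|x_\nu|\,dS
\]
is nondecreasing in $r$. More precisely, for $0<r_1<r_2\le2R$,
\begin{equation}\label{eq:mono}
 Y_h(t,r_2)-Y_h(t,r_1)\ge\int_{r_1}^{r_2}\frac1{r^{n+1}}\int_{B_r}|x_\nu|\,|D_he(t,x)|\,dx\,dr .
\end{equation}
Moreover $K_h\le C|x_\nu|$ in $B_{2R}$, with $C$ independent of $t$ and $h$.
\end{theorem}

\begin{proof}
By symmetry, $D_hu$ and $D_he(-1,\cdot)$ vanish on the mirror. In particular $|D_he(-1,x)|\le C_0|x_\nu|$. Apply \eqref{eq:kato} to the two translates of the solution and integrate in time. Since $\Delta(|x_\nu||x|^2)\ge|x_\nu|$, we obtain
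\[
 \Delta K_h(t,\cdot)\ge|D_he(t,\cdot)|\qquad\text{in }B_{4R}.
\]
The function $K_h(t,\cdot)$ is continuous, zero on the mirror, and positive off it.

If $k$ is smooth and vanishes near the mirror, Green's identity gives
\[
 \frac{d}{dr}\Big(\frac1{r^{n+1}}\int_{\partial B_r}k\,|x_\nu|\Big)=\frac1{r^{n+1}}\int_{\partial B_r}\Big(\partial_rk-\frac kr\Big)|x_\nu|=\frac1{r^{n+1}}\int_{B_r}|x_\nu|\,\Delta k .
\]
We apply this to mollifications of $(K_h-\e)_+$. This function is subharmonic, and its Laplacian is at least $|D_he|$ on $\{K_h>\e\}$. Letting $\e\to0$ proves \eqref{eq:mono}.

As $\nabla u$ is locally integrable, $K_h(t,\cdot)$ is bounded in $L^1(B_{4R})$, uniformly in $t$ and $h$. Being subharmonic, it is at most a constant $C$ in $\overline B_{3R}$. On each half of $B_{3R}$, compare it with the harmonic function equal to $C$ on the hemisphere and to $0$ on the mirror. This gives the last assertion.
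\end{proof}

The bound on $K_h$ shows that $Y_h\le C$. Letting $r_1\to0$ and $h\to0$ in \eqref{eq:mono}, we find that $\partial_\nu e(t)$ is a measure off the mirror, and that
\begin{equation}\label{eq:dini}
 \int_0^{2R}\Big(\frac1{r^n}\int_{B_r}|x_\nu|\,d|\partial_\nu e(t)|\Big)\frac{dr}r\le C\qquad\text{for every }t\in[-1,0].
\end{equation}

\begin{corollary}\label{cor:cone}
Suppose that a solution is symmetric in $\nu^\perp$ and that $(-1,0)$ is an interior point of one of the phases. Then every weak-$*$ limit of $\chi(0,r_k\,\cdot)$, $r_k\to0$, is independent of $x_\nu$. For an axisymmetric solution, such a limit depends only on the axial variable.
\end{corollary}

\begin{proof}
The inner integral in \eqref{eq:dini} is monotone in $r$, so the expression in parentheses tends to zero as $r\to0$. Since $u$ is continuous, any limit is independent of $x_\nu$ on each side of the mirror. It is also even.
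\end{proof}

From now on we assume (1--3) and use all $n$ mirrors.

\begin{lemma}\label{lem:quad}
For small $|x|$ and $r$,
\begin{equation}\label{eq:quad}
 \int_{-1}^0|u(t,x)-u(t,0)|\,dt\le C|x|^2\qquad\text{and}\qquad\Theta(r)\le C .
\end{equation}
\end{lemma}

\begin{proof}
Write $x=\sum c_i\nu_i$, where $|c_i|\le C|x|$, and go from $0$ to $x$ in $n$ steps. By the bound on $K_h$ with $h=|c_i|/2$, the $i$th step contributes at most $C|c_i||x|$ to the integral.

For the second estimate, test \eqref{eq:flux} with a cutoff $\zeta$ on scale $r$. Since $\int\Delta\zeta=0$, we may subtract $u_\pm(t,0)$ from $u_\pm$, and the first estimate applies.
\end{proof}

\begin{lemma}\label{lem:pure}
For each $\e>0$ there is $C_\e$ such that, for every $t\in[-1,0]$, the set of $r\in(0,R)$ with
\[
 \fint_{B_r}|\chi(t,x)-f(t,r)|\,dx>\e
\]
has logarithmic measure at most $C_\e$.
\end{lemma}

\begin{proof}
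There is $c_\e>0$ with the following property. If $|v|\le\|e\|_\infty$ on $B_1$, $v$ is invariant under the $n$ reflections, and $\sum_i\int_{B_1}|x\cdot\nu_i|\,d|\partial_{\nu_i}v|\le c_\e$, then $\fint|v-\fint v|\le\e/2$. Indeed, otherwise a sequence of counterexamples converges in $L^1$ to a function which is constant on each component of the complement of the mirrors. This limit is even across each mirror, so it is constant, a contradiction.

By \eqref{eq:dini}, this applies to $v=e(t,r\,\cdot)$ outside a set of radii of logarithmic measure $C/c_\e$. For $r$ below some $r_\e$, the oscillation of $u(t,\cdot)$ on $B_r$ is less than $\e/2$, and we may replace $e$ by $\chi$.
\end{proof}

\subsection{Screening}

The next lemma says that water cannot heat a given scale unless it fills almost all of a long range of larger scales. Let
\[
 F(t;r,M)=\frac1{\log M}\int_r^{Mr}f(t,\rho)\,\frac{d\rho}\rho .
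\]

\begin{lemma}\label{lem:screen}
Let $\d\in(0,1/4)$, let $M$ be large depending on $\d$, and let $r$ be small depending on $\d$ and $M$. If $F(\cdot\,;r,M)\le1-\d$ on an interval $I\subset[-1,0]$, then
\[
 \sup_{B_r}\int_Iu_+\,dt\le M^{-3}r^2\qquad\text{and}\qquad\sup_{I\times B_r}u_+\le M^{-3}.
\]
If instead $F(\cdot\,;r,M)\ge\d$ on $I$, the same bounds hold for $u_-$.
\end{lemma}

\begin{proof}
The two cases are proved in the same way, and we treat the first. At each time in $I$ we have $u\le0$ somewhere in $B_{Mr}$. So $u_+\le\eta$ on $I\times B_{Mr}$, where $\eta\to0$ as $Mr\to0$ by the continuity of $u$. This gives the second bound.

Choose $\e=\e(\d)$ so that $\theta=2^{n+2}\e/\d$ satisfies $\theta^{\d/4}\le\exp(-n-6)$. By \eqref{eq:quad}, we can divide $I$ into at most $CM^n/\e$ intervals $I'=[a,b]$ with $\mu_+^{I'}(B_{Mr})\le\e|B_r|$. Fix one of them and put $p=\int_{I'}u_+\,dt$. By \eqref{eq:flux}, $\Delta p\ge-\eta$ in $B_{Mr}$.

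The radii $\rho\in[r,Mr]$ with $f(a,\rho)\le1-\d/2$ have logarithmic measure at least $\frac\d2\log M$. We discard those in the exceptional set of Lemma \ref{lem:pure}. If $M$ is large, we can select from the rest radii $\rho_1>\dots>\rho_J\ge2r$ with $\rho_{i+1}\le\rho_i/2$ and $J\ge\frac\d4\log M$. For $Z=\{p>0\}\cap B_{\rho_i}$, \eqref{eq:wet} gives
\[
 \frac\d2|Z|\le\int_Z(1-\chi(a))+\e|B_{\rho_i}|\le2\e|B_{\rho_i}| .
\]
The mean value inequality on balls of radius $\rho_i/2$ then yields
\[
 \sup_{B_{\rho_i/2}}p\le\theta\sup_{B_{\rho_i}}p+\eta\rho_i^2 .
\]
Since $p$ vanishes somewhere in $B_{\rho_1}$, \eqref{eq:quad} shows that $p\le CM^2r^2$ in that ball. Iterating, we get $\sup_{B_r}p\le C(M^{-n-6}+\eta)M^2r^2$. Summing over the intervals $I'$ gives
\[
 \sup_{B_r}\int_Iu_+\,dt\le C(\d)\big(M^{-4}+\eta M^{n+2}\big)r^2 .
\]
Now take $M$ large and then $r$ small.
\end{proof}

\section{Resolution into one-phase fronts}\label{sec:fronts}

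\subsection{Counting the fronts}

Call a sequence of triples $(r,\d,M)=(r_k,\d_k,M_k)$ \emph{admissible} if $\d\to0$, $M\to\infty$, $M^2r\to0$, and Lemma \ref{lem:screen} applies with parameters $\d,M$ at radius $Mr$. Any sequence $r_k\to0$ can be completed to an admissible one, with $M_k$ tending to infinity as slowly as we like.

Given an admissible sequence, consider the continuous function $F(t)=F(t;Mr,M)$, which vanishes at $t=-1$. Let $\t_0<\dots<\t_{q-1}$ be the successive times in $[-1,0)$ at which $F$ first reaches $1-\d$, then $\d$, then $1-\d$, and so on. Put $\t_q=0$, $I_0=[-1,\t_0]$ and $I_j=[\t_{j-1},\t_j]$. Comparing with the total variation of $F$, we have
\begin{equation}\label{eq:q}
 (1-2\d)\,q\le\sup_{[Mr,M^2r]}\Theta\le C .
\end{equation}

On $I_j$ we have $F\ge\d$ if $j$ is odd, and $F\le1-\d$ if $j$ is even. By Lemma \ref{lem:screen} and \eqref{eq:flux}, for every fixed $L$,
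\begin{equation}\label{eq:inactive}
 \sup_{B_{Lr}}\int_{I_j}u_\mp\,dt=o(r^2),\qquad\mu_\mp^{I_j}(B_{Lr})=o(r^n),
\end{equation}
with the sign $-$ for odd $j$ and $+$ for even $j$. Near the origin and for $t\in I_0$, \eqref{eq:flux} gives $\chi(t)+\mu_-^{[-1,t]}=\mu_+^{[-1,t]}$. So both fluxes are negligible on $I_0$, and
\begin{equation}\label{eq:start}
 \chi(t,r\,\cdot)\to0\quad\text{in }L^1_\loc,\text{ uniformly for }t\in I_0 .
\end{equation}
Using \eqref{eq:flux} on the other intervals, we obtain
\begin{equation}\label{eq:sum}
 \Theta(\rho r)=\sum_{j=1}^q\big|f(\t_j,\rho r)-f(\t_{j-1},\rho r)\big|+o(1)\le q+o(1),
\end{equation}
locally uniformly for $\rho\in(0,\infty)$.

\begin{lemma}\label{lem:count}
There is an integer $m\ge1$ such that, along every admissible sequence, $q=m$ eventually. Moreover, no term of the sum in \eqref{eq:sum} tends to zero locally uniformly on an interval $0<\rho<\rho_0$.
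\end{lemma}

\begin{proof}
Let $m$ be the least integer with the following property: for some $c\in(m,m+1)$ there are $r_k\to0$ and $L_k\to\infty$, with $L_kr_k\to0$, such that $\Theta\le c$ on $[r_k,L_kr_k]$. It exists because $\Theta$ is bounded.

We claim that $\Theta(r)\le c$ for all small $r$. If not, choose $r_k'\le r_k$ with $\Theta(r_k')>c$ and within a factor $2$ of the supremum of such radii. Then $\Theta\le c$ on $[2r_k',L_kr_k']$. Complete $r_k'$ to an admissible sequence with $M_k^2\le L_k$. Now \eqref{eq:q} gives $q\le m$, and \eqref{eq:sum} gives $\Theta(r_k')\le m+o(1)$. This is a contradiction.

By the claim and \eqref{eq:q}, $q\le m$ eventually along every admissible sequence. Suppose that along some sequence either $q<m$, or a term tends to zero as in the statement. Then $\Theta(\rho r)\le m-1+o(1)$ locally uniformly for $0<\rho<\rho_0$. A diagonal argument produces arbitrarily long ranges of small scales on which $\Theta\le m-\frac12$. This contradicts the minimality of $m$.

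Finally, let $p=\int_{-1}^0u_+\,dt$. By \eqref{eq:flux} and \eqref{eq:wet}, $\Delta p\ge1$ on $\{p>0\}\cap B_R$. If $p$ vanished near the origin, then $\chi$ would be nonincreasing, hence zero, there. This is excluded by (3). So $\sup_{B_r}p\ge r^2/2n$ by nondegeneracy, and \eqref{eq:inactive} rules out $q=0$.
\end{proof}

We now fix functions $\d(r)$ and $M(r)$ that make every sequence $r_k\to0$ admissible. This defines $\t_j(r)$ and $I_j(r)$ for $0\le j\le m$. By (3), $\t_0(r)\to0$.

\subsection{Blow-up limits}

\begin{lemma}\label{lem:stage}
Let $1\le j\le m$. Suppose that $\chi(\t_{j-1}(r),r\,\cdot)$ converges as stated in Theorem \ref{thm:main}(i), and that
\begin{equation}\label{eq:center}
 \int_{I_j(r)}|u(s,0)|\,ds=o(r^2).
\end{equation}
Then Theorem \ref{thm:main}(ii) holds for this $j$, and $\chi(\t_j(r),r\,\cdot)$ converges as stated in (i).
\end{lemma}

\begin{proof}
We take $j$ odd; the even case follows by exchanging the phases. By \eqref{eq:quad} and \eqref{eq:center}, $|w_k(x)|\le C|x|^2+o(1)$. Also
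\[
 \Delta w_k=e(t_k,r_k\,\cdot)-e(\t_{j-1},r_k\,\cdot).
\]
This is bounded, and differs from $\chi(t_k,r_k\,\cdot)$ by a function tending to zero in $L^1_\loc$, because $u$ is continuous and $u(0,0)=0$. So a subsequence converges in $C^1_\loc$ to some $w\in W^{2,2}_\loc$ with $|w|\le C|x|^2$, and $\chi(t_k,r_k\,\cdot)\rightharpoonup\Delta w$.

By \eqref{eq:inactive}, $w\ge0$. On compact subsets of $\{w>0\}$, \eqref{eq:wet} and \eqref{eq:inactive} give $\chi(t_k,r_k\,\cdot)\to1$. On $\{w=0\}$ we have $\Delta w=0$ a.e. Hence $\Delta w=1_{\{w>0\}}$, and the phases converge strongly.

If $\{w=0\}$ is null, then $\Delta w=1$ and $w$ is a quadratic form. Otherwise we use the classification of global solutions. No nonzero vector is fixed by all $n$ reflections. This excludes half-spaces, paraboloids and cylinders over paraboloids, which have a distinguished direction. It also forces an ellipsoid, or a cylinder over one, to be centered at the origin.

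Now take $t_k=\t_j(r_k)$. If $\{w=0\}$ had positive measure, it would contain a ball $B_{\rho_0}$. Then the $j$th term in \eqref{eq:sum} would tend to zero for $\rho<\rho_0$, contrary to Lemma \ref{lem:count}. So $\chi(\t_j(r),r\,\cdot)\to1$.
\end{proof}

Since $u(s,0)\le0$ for $s<0$, \eqref{eq:center} holds for $j=1$ by \eqref{eq:inactive}. Together with \eqref{eq:start}, this means that Lemma \ref{lem:stage} applies to $j=1$. The next lemma shows that the first front shields the origin from all later ones.

\begin{lemma}\label{lem:center}
$\int_{\t_1(r)}^0|u(s,0)|\,ds=o(r^2)$. In particular, \eqref{eq:center} holds for all $1\le j\le m$.
\end{lemma}

\begin{proof}
Fix $\e>0$, let $r$ be small, and let $\t_1(r)\le s<0$. Then $\Theta(s,\e r)\ge f(\t_1(r),\e r)>1/2$. By (3), $\Theta(s,\rho)=0$ for very small $\rho$. So there is $\rho=2^{-i}\e r$, $i\ge0$, with
\[
 \Theta(s,\rho)>\tfrac12\ge\Theta(s,\rho/2).
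\]
As $f(\t_1(\rho),\rho/2)$ is close to $1$, the second inequality forces $s<\t_1(\rho)$. Hence $\mu_-^{[-1,s]}(B_\rho)=o(\rho^n)$, and $f(s,\rho)=\Theta(s,\rho)-o(1)\ge1/3$.

Thus $u(s,\cdot)\ge0$ on at least a third of $B_\rho$, while $u(s,0)\le0$. It follows that
\[
 |u(s,0)|\le3\sum_{i\ge0}\fint_{B_{2^{-i}\e r}}|u(s,x)-u(s,0)|\,dx .
\]
By \eqref{eq:quad}, the time integral of the right side is at most $C\e^2r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (i) and (ii) follow by induction on $j$ from \eqref{eq:start} and Lemmas \ref{lem:stage} and \ref{lem:center}. For later use we note that \eqref{eq:sum} now gives
\begin{equation}\label{eq:m}
 m=\lim_{r\to0}\Theta(r).
\end{equation}

For (iii), exchange the phases if necessary so that $\chi(0,r\,\cdot)\to1$. Let $Q_\rho=[-\rho^2,0]\times B_\rho$. By \eqref{eq:flux} and continuity, $\mu_+(Q_\rho)=o(\rho^n)$. Since $1-\chi(t)\le1-\chi(0)+\mu_+^{[t,0]}$, the set $\{u<0\}$ has vanishing density in $Q_\rho$. The mean value inequality for subcaloric functions gives $\sup_{Q_{\rho/2}}u_-\le o(1)\sup_{Q_\rho}u_-$. Therefore $\sup_{Q_\rho}u_-=O(\rho^N)$ for every $N$.

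Under the hypothesis of (iii), a definite part of the freezing in $I_{m-1}(r_k)$ takes place after $t_k$. More precisely, (i) and (ii) show that $\int_{t_k}^0u_-\,dt\ge cr_k^2$ at some point of $B_{Cr_k}$. Hence $cr_k^2\le C_N(|t_k|^{1/2}+r_k)^N$ for every $N$, which proves (iii).
\end{proof}

\section{Potential estimates at the center}\label{sec:potential}

In this section and the next we also assume (4). We exchange the phases if $m$ is even, so that $I_m(r)$ is a melting stage.

\subsection{The outermost front}

Each $\nu_i$ is an eigenvector of any quadratic form invariant under the reflections. So by (4) such a form is a multiple of $|x|^2$. The nonzero limits in Theorem \ref{thm:main}(ii) are therefore the radial solutions $w_a$ with zero set $\overline B_a$, $a\ge0$. If $a>b$, then $w_b>w_a$ for $|x|>b$.

Let $T(r)$ be the last time at which $f(\cdot,2^{1/n}r)\le1/2$. By Theorem \ref{thm:main}, $T(ar)\in I_m(r)$ for small $r$, and
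\begin{equation}\label{eq:T}
 \chi(T(ar),r\,\cdot)\to1_{\{|x|>a\}},\qquad\frac1{r^2}\int_{T(ar)}^{T(br)}u(s,rx)\,ds\to w_b-w_a ,
\end{equation}
locally uniformly in $a,b>0$. Since $u\to0$ and $\int_{I_m}u_-\,dt=o(r^2)$, it follows that
\begin{equation}\label{eq:slow}
 r^{-2}\big(T(br)-T(ar)\big)\to+\infty\qquad\text{if }a>b .
\end{equation}

Fix a small $r_0$ and define
\[
 g(t)=\sup\{r\le r_0:T(r)\ge-t\}.
\]
This function is positive and nondecreasing. It tends to zero with $t$, because $f(0,\cdot)$ is close to $1$ on $(0,2r_0]$. For each $\e>0$ and small $t$ we have $T((1+\e)g)<-t\le T((1-\e)g)$. By \eqref{eq:inactive}, $\chi$ is nondecreasing on $I_m$ up to a negligible error. Hence
\begin{equation}\label{eq:g}
 \chi(-t,g(t)\,\cdot)\to1_{\{|x|>1\}}\ \text{ in }L^1_\loc,\qquad\frac{g^2(t)}t\to0 .
\end{equation}

Convergence in measure would still allow a dust of ice behind the front, and this could absorb heat. We now exclude it. We write $O(r^\infty)$ for a quantity that is $O(r^N)$ for every $N$.

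\begin{lemma}\label{lem:cold}
$S(r):=\sup\{u_-(t,x):T(r)\le t\le0,\ |x|\le8r\}=O(r^\infty)$.
\end{lemma}

\begin{proof}
For $t\ge T(r)$, the set $\{u(t,\cdot)<0\}$ meets $B_{8r}\setminus B_{2r}$ in measure $o(r^n)$, by \eqref{eq:T} and \eqref{eq:inactive}. The mean value inequality gives $u_-\le o(1)S(r)$ on $\partial B_{4r}$ for $t\ge T(r)+r^2$. By the maximum principle,
\[
 u_-\le\Big(o(1)+C\exp\big(-c(t-T(r))/r^2\big)\Big)S(r)\qquad\text{in }B_{4r}.
\]
With \eqref{eq:slow}, this gives $S(r/2)\le o(1)S(r)$.
\end{proof}

\begin{lemma}\label{lem:clean}
After decreasing $r_0$, we have $u(-t,x)>0$ for $(1+o(1))g(t)\le|x|\le r_0$ as $t\searrow0$.
\end{lemma}

\begin{proof}
Fix $\e\in(0,1/8)$, and put $t_0=T(3r)$ and $t_i=T((1-i\e)r)$ for $i=2,3,4$. By the definition of $g$, it suffices to show that $u>0$ on $[t_4,0]\times\partial B_r$ for all small $r$. Let $B$ be a ball of radius $\rho=\e r$ centered on $\partial B_r$.

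\emph{Little ice is left in $B$.} By Lemma \ref{lem:cold}, $u_-=O(r^\infty)$ on $[t_0,0]\times B_{3r}$. So $\mu_-^{[t_0,0]}(B)=O(r^\infty)$ by \eqref{eq:flux}. By \eqref{eq:T}, $\int_{t_0}^{t_2}u_+\,dt>0$ on $B$. Hence \eqref{eq:wet} gives
\begin{equation}\label{eq:dust}
 \int_B(1-\chi(t))\,dx=O(r^\infty)\qquad\text{for }t_2\le t\le0 .
\end{equation}

\emph{At some time none is left near the center of $B$.} By \eqref{eq:T}, $\int_{t_2}^{t_3}u\,dt\ge cr^2$ on $B$. The interval $[t_2,t_3]$ has length at most $1$, and its initial part of length $\rho^2$ contributes only $o(r^2)$. So there is $s\in[t_2+\rho^2,t_3]$ such that the mean of $u$ over $[s,s+\rho^2]\times\frac12B$ is at least $cr^2$, with a smaller $c$. Put $s_*=s+3\rho^2$. By \eqref{eq:slow}, $s_*<t_4$.

Let $\tilde u$ be caloric in $Q=[s-\rho^2,s_*]\times B$ and equal to $u$ on the parabolic boundary. The function $Z=\int_{s-\rho^2}^t(u-\tilde u)\,dt'$ has zero data and solves $Z_t-\Delta Z=\chi(s-\rho^2)-\chi(t)$. The $L^2$ estimate for $Z_t$ and \eqref{eq:dust} give $\|u-\tilde u\|_{L^2(Q)}=O(r^\infty)$. Also $\tilde u\ge-O(r^\infty)$. By Harnack's inequality, $\tilde u\ge2\d$ on $[s_*-\rho^2,s_*]\times\frac12B$, where $\d=c'r^2$. In this cylinder $u\ge-\d$ and $|\{u<\d\}|=O(r^\infty)$. Lemma \ref{lem:DG} now shows that $u(s_*,\cdot)>0$ on $\frac14B$.

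\emph{No ice returns.} Let $p=\int_{s_*}^0u_-\,dt$. By \eqref{eq:flux} and \eqref{eq:wet} with the phases exchanged, $\Delta p\ge1$ on $\{p>0\}\cap\frac14B$. Since $p=O(r^\infty)$, nondegeneracy forces $p=0$ on $\frac18B$. So $u$ is nonnegative, hence caloric, hence positive, on $[s_*,0]\times\frac18B$.
\end{proof}

\subsection{The potential representation}

Fix a small $t_*>0$. Let $\mu$ be the restriction of $\mu_+$ to $(-t_*,0)\times B_{r_0}$, written in variables $(s,y)$ with $s$ the time before the singularity. By Lemma \ref{lem:clean}, $\mu$ is carried by $\{|y|\le2g(s)\}$, where $|y|^2/s\to0$ as $s\to0$. Define
\[
 \Psi(s,y)=\int_0^sG(\sigma,y)\,d\sigma,\qquad V(\t)=\mu(\{s<\t\}),
\]
\[
 A(\t)=\int_{s<\t}G(s,y)\,d\mu,\qquad\Phi(\t)=\int_{s<\t}\Psi(s,y)\,d\mu .
\]
The spatial marginal of $\mu$ on $\{s<\t\}$ is $\chi(0)-\chi(-\t)+\mu_-^{[-\t,0]}$. After rescaling by $g(\t)$, it converges in total variation to $1_{B_1}$, by \eqref{eq:g} and \eqref{eq:inactive}. In particular $V\sim|B_1|g^n$. Since $\Psi\ge c|y|^{2-n}$ on the support of $\mu$, we have $\Phi\ge cg^2$.

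Let $\zeta$ be a cutoff supported in $B_{r_0}$ and equal to $1$ on $B_{r_0/2}$. Testing the definition of $\mu_+$ with $\zeta(y)G(s-t,y)$, and using the continuity of $u_+$, we get
\begin{equation}\label{eq:rep}
 u_+(-t,0)=H(t)-\int_{s>t}G(s-t,y)\,d\mu\qquad\text{for }0\le t\le t_*/2 .
\end{equation}
The function $H$ collects the initial and cutoff terms and is smooth. Taking $t=0$ shows that $H(0)=\int G(s,y)\,d\mu$. In particular $A$ is finite.

\begin{lemma}\label{lem:lower}
$\t=o(A(\t))$ as $\t\to0$.
\end{lemma}

\begin{proof}
A point has zero capacity. So for small $\e$, the first Dirichlet eigenvalue $\lambda$ of $-\Delta+\frac\xi2\cdot\nabla$ on $\{\e<|\xi|<1/\e\}$ is less than $1/2$. Let $\phi>0$ be the eigenfunction. The function whose value at $(-t,x)$ is $t^\lambda\phi(x/\sqrt t)$ is caloric in a shrinking annulus and vanishes on its sides. For small $t$, the closed annulus lies in $\{u>0\}$ by Lemma \ref{lem:clean}. Hence $u(-t,x)\ge ct^\lambda\phi(x/\sqrt t)$ there. Testing with $\zeta G$ over $0<s<\t$ gives
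\[
 A(\t)=\int\zeta(y)\,u_+(-\t,y)\,G(\t,y)\,dy+O(\t)\ge c\t^\lambda-C\t .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:balance}
As $\t\to0$, $\Phi(\t)\sim\t A(\t)$.
\end{theorem}

\begin{proof}
Integrate \eqref{eq:rep} over $0<t<\t$. The left side contributes $o(g^2(\t))$ by \eqref{eq:center}, and this is $o(\Phi(\t))$. Using the formula for $H(0)$ and Lemma \ref{lem:lower}, we obtain
\begin{equation}\label{eq:balance}
 (1+o(1))\Phi(\t)+\int_{s>\t}E(s,y)\,d\mu=(1+o(1))\,\t A(\t),
\end{equation}
where
\[
 E(s,y)=\int_{s-\t}^sG(\sigma,y)\,d\sigma-\t G(s,y).
\]

The function $G(\cdot,y)$ is decreasing for $\sigma\ge\sigma_*=|y|^2/2n$. Since $\int_0^1\sigma^{-n/2}\,d\sigma=\infty$, we also have
\begin{equation}\label{eq:big}
 \frac1{sG(s,y)}\int_{\sigma_*}^sG(\sigma,y)\,d\sigma\to\infty\qquad\text{as }\frac{|y|^2}s\to0 .
\end{equation}
So $E\ge0$ on the support of $\mu$ if $t_*$ is small: use the monotonicity when $s-\t\ge\sigma_*$, and \eqref{eq:big} otherwise. Thus $\Phi(\t)\le(1+o(1))\t A(\t)$.

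It follows that $A$ is slowly varying. Indeed, by \eqref{eq:big},
\[
 A(\t)-A(\t/2)\le\frac2\t\int_{s<\t}sG(s,y)\,d\mu=o\Big(\frac{\Phi(\t)}\t\Big)=o(A(\t)).
\]
In particular $A(2^i\t)\le C2^{i/2}A(\t)$. By dominated convergence,
\[
 \t\int_{s>\t}\frac{dA(s)}s\le\sum_{i\ge0}2^{-i}\big(A(2^{i+1}\t)-A(2^i\t)\big)=o(A(\t)).
\]

Now fix $\eta>0$. For $s\ge(1+\eta)\t$, the bound $|\partial_\sigma G|\le C\sigma^{-n/2-1}$ gives $E\le C_\eta\t^2s^{-1}G(s,y)$. This range therefore contributes $o(\t A(\t))$ to \eqref{eq:balance}. For $\t<s<(1+\eta)\t$ we use $E\le\Psi$. Altogether,
\[
 (1-o(1))\,\t A(\t)\le\Phi((1+\eta)\t).
\]
Replace $\t$ by $\t/(1+\eta)$, use the slow variation of $A$, and let $\eta\to0$.
\end{proof}

\section{ODE analysis}\label{sec:ode}

Set
\[
 h(t)=\frac{g^2(t)}t,\qquad\mathcal B(t)=\int_0^th^{n/2}(s)\,\frac{ds}s .
\]
We first express $\Phi$ and $A$ in these terms. By \eqref{eq:quad}, the spatial marginal of $\mu$ gives mass at most $C\rho^n$ to $B_\rho$. This makes the kernels $|y|^{2-n}$ and $\log|y|$ uniformly integrable at the origin in the rescaled limits below.

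If $n\ge3$, then on the support of $\mu$ the kernel $\Psi$ is asymptotic to $|y|^{2-n}/((n-2)\w_{n-1})$. So $\Phi\sim g^2/(2(n-2))$, and Theorem \ref{thm:balance} gives
\[
 A\sim\frac h{2(n-2)} .
\]

If $n=2$, then $4\pi\Psi=\log(s/|y|^2)+O(1)$, and hence
\[
 4\pi\Phi(t)=V(t)\log\frac1{h(t)}+O(g^2(t))-\int_0^tV(s)\,\frac{ds}s .
\]
Here $\Psi\to\infty$ uniformly on the support of $\mu$ as $s\to0$. So $V=o(\Phi)=o(tA)$, and the last two terms are $o(tA)$. Thus
\[
 A\sim\frac14\,h\log\frac1h .
\]

In all dimensions, an integration by parts gives
\[
 (4\pi)^{n/2}A(t)\sim\int_0^ts^{-n/2}\,dV(s)\sim\frac{\w_{n-1}}n\,h^{n/2}(t)+\frac{\w_{n-1}}2\,\mathcal B(t).
\]
The first term on the right is $o(A)$ by the formulas above. We conclude that
\begin{equation}\label{eq:ode}
 h\sim\kappa\mathcal B\ \text{ with }\ \kappa=\frac{(n-2)\w_{n-1}}{(4\pi)^{n/2}}\quad(n\ge3),\qquad\quad h\log\frac1h\sim\mathcal B\quad(n=2).
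\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
By \eqref{eq:g} and Lemma \ref{lem:clean}, only the formula for $g$ remains. Use the variable $\ell=|\log t|$, in which $\dot{\mathcal B}=-h^{n/2}$.

For $n\ge3$, \eqref{eq:ode} gives $\frac d{d\ell}\mathcal B^{1-n/2}\to\frac{n-2}2\kappa^{n/2}$. Hence $h^{1-n/2}\sim\frac{n-2}2\kappa\ell$, that is, $h^{1/2}\sim c_n\ell^{-1/(n-2)}$.

For $n=2$, let $b=\log(1/\mathcal B)$. Then \eqref{eq:ode} gives $\log(1/h)\sim b$ and $\dot b=h/\mathcal B\sim1/b$. Hence $\log(1/h)\sim\sqrt{2\ell}$.

Since $g=\sqrt{th}$, this is \eqref{eq:HV}.
\end{proof}

\section{Singularities with several fronts}\label{sec:exist}

We prove Theorem \ref{thm:exist} by a topological argument. In this section time starts at $0$. Let
\[
 \Sigma=\Big\{a\in[0,\infty)^m:\sum_ja_j=\frac12\Big\},\qquad r_j=a_j+\dots+a_m .
\]
For $a\in\Sigma$, take the initial temperature $\prod_{j=1}^m(|x|^2-r_j^2)$ in $B_1$, and keep the boundary temperature at its initial value $b>0$. There is a unique weak solution $u^a$ \cite{F}, which is radial and satisfies $|u^a|\le b$. It is continuous up to the parabolic boundary, with a modulus independent of $a$ \cite{dB,dB2,Li}. So it depends continuously on $a$, locally uniformly in time.

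The function $\int_0^t(b-u^a)\,ds$ has uniformly bounded Laplacian and vanishes on $\partial B_1$, so it is bounded. Its integrand is nonnegative and uniformly continuous. Therefore $u^a\to b$ uniformly as $t\to\infty$.

Suppose that $a$ is interior to $\Sigma$. By Lemma \ref{lem:radial}, there is a maximal $T_a\in(0,\infty)$ such that, for $t<T_a$, the zero set consists of $m$ continuous curves $\gamma_1(t)>\dots>\gamma_m(t)>0$. Put $\gamma_0=1$ and $\gamma_{m+1}=0$. In the \emph{$j$th layer} $\{\gamma_{j+1}<|x|<\gamma_j\}$, the sign of $u^a$ is $(-1)^j$.

The curves have limits at $T_a$, since at almost every radius the temperature changes sign only finitely often (see the proof of Lemma \ref{lem:radial}). Away from the limiting radii, $u^a(T_a,\cdot)\ne0$ by the strong maximum principle. If these radii were distinct and positive, Lemma \ref{lem:radial} would extend the curves. So
\[
 J(a)=\{1\le j\le m:\gamma_j(T_a)=\gamma_{j+1}(T_a)\}
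\]
is not empty. For $a\in\partial\Sigma$, set $T_a=0$ and $J(a)=\{j:a_j=0\}$.

\begin{lemma}\label{lem:usc}
If $a^k\to a$, then $J(a^k)\subset J(a)$ for large $k$.
\end{lemma}

\begin{proof}
This is clear for $a^k\in\partial\Sigma$, so let the $a^k$ be interior. For each $l\notin J(a)$, including $l=0$, choose a continuous curve $c_l$ on $[0,T_a+\d]$ which lies in the $l$th layer of $u^a$ up to time $T_a$ and is constant afterwards. If $\d$ is small, then $(-1)^lu^a>0$ along $c_l$, and the same holds for $u^{a^k}$ when $k$ is large. If $T_{a^k}\le T_a+\d$, it follows that $l\notin J(a^k)$, and we are done.

Suppose instead that $T_{a^k}>T_a+\d$ along a subsequence. Let $j=\min J(a)$. Consider the region between $c_{j-1}$ and the next curve $c_l$ inside it, or the ball bounded by $c_{j-1}$ if there is none. There $u^a(T_a,\cdot)$ vanishes at exactly one radius. By Lemma \ref{lem:radial}, for times in $I=[T_a+\d/2,T_a+\d]$ the zero set of $u^a$ in this region is either empty or a single curve $\gamma$. The first case is impossible, since $u^{a^k}$ vanishes on $\gamma_j^k$.

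In the second case $\gamma_j^k$ and $\gamma_{j+1}^k$ both converge to $\gamma$ on $I$. Say that the $j$th layer is water. Its enthalpy $\int(1+u^{a^k})\,dx$ tends to zero uniformly on $I$. By \eqref{eq:flux}, this enthalpy decreases over $I$ by at least the mass of $\mu_-$ on $\gamma_j^k$. So that mass tends to zero. Passing to the limit in the $(j-1)$st layer, we find that $|u^a|1_{\{|x|>\gamma\}}$ is caloric across $\gamma$. But it is zero on one side and positive on the other, contrary to the strong maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The sets $\Sigma_j=\{a:j\in J(a)\}$ cover $\Sigma$ and are closed by Lemma \ref{lem:usc}. Each $\Sigma_j$ contains the facet $\{a_j=0\}$. As in the Knaster--Kuratowski--Mazurkiewicz lemma, they have a common point. Otherwise the vector $(\operatorname{dist}(a,\Sigma_j))_j$, suitably normalized, would define a continuous map from $\Sigma$ to $\partial\Sigma$ sending each facet into itself. Its restriction to $\partial\Sigma$ would be homotopic to the identity, which is impossible.

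A common point $a$ is interior, because $\sum a_j>0$. For this $a$, all $m$ spheres reach the origin at time $T_a$. After a translation, a rescaling, and an exchange of phases if $m$ is even, assumptions (1--4) hold.

It remains to compute the limit in \eqref{eq:m}. On $\gamma_j$, let $\kappa_j^{\rm out}$ and $\kappa_j^{\rm in}$ be the fluxes from the outer and the inner layer. Then $\kappa_j^{\rm out}-\kappa_j^{\rm in}=-\partial_t1_{B_{\gamma_j}}$, whose time integral is $1$ near the origin. All of $\kappa_j^{\rm in}$ in $B_r$ is produced after the first time $t_r$ at which $\gamma_j=r$. Its total mass after that time is at most $\int_{B_r}|u(t_r,x)|\,dx=o(r^n)$. Hence $\Theta(r)=m+o(1)$.
\end{proof}

\section{Appendix}

\subsection{A De Giorgi lemma}

The following is the standard first step in the proof of continuity \cite{CE,dB}. We recall the argument because the power of $\d$ matters in Lemma \ref{lem:clean}.

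\begin{lemma}\label{lem:DG}
There is $c=c(n)>0$ with the following property. Let $0<\d\le1$, and let $u\ge-\d$ be a solution on $[-1,0]\times B_1$ with $|\{u<\d\}|\le c\,\d^{(n+2)/2}$. Then $u\ge\d/2$ on $[-1/4,0]\times B_{1/2}$.
\end{lemma}

\begin{proof}
For $\d/2\le k\le\d$, test the equation with $(k-u)_+\zeta^2$. The quantity under the time derivative is $\frac12(k-u)_+^2+k(1-\chi)$, which is at most $3\d\,1_{\{u<k\}}$. So
\[
 \sup_t\int(k-u)_+^2\zeta^2+\iint|\nabla((k-u)_+\zeta)|^2\le C\d\,\big\||\zeta_t|+|\nabla\zeta|^2\big\|_\infty\,|\{u<k\}\cap\operatorname{supp}\zeta| .
\]
Take the levels $k_i=\frac\d2(1+2^{-i})$ and the usual shrinking cylinders, and let $y_i$ be the measure of $\{u<k_i\}$ in the $i$th cylinder. The parabolic Sobolev inequality gives $y_{i+1}\le C^{i+1}\d^{-1}y_i^{1+2/(n+2)}$. The hypothesis then implies $y_i\to0$.
\end{proof}

\subsection{Radial interfaces}

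\begin{lemma}\label{lem:radial}
Let $U$ be a ball or an annulus centered at the origin, and let $u$ be a radial solution, continuous on $[t_1,t_2]\times\overline U$. Suppose that $u\ne0$ on the lateral boundary and that $u(t_1,\cdot)$ vanishes at exactly one radius. If $u(t_1,\cdot)$ does not change sign, then $u\ne0$ for $t>t_1$. If it does, the zero set is the graph $|x|=\gamma(t)$ of a continuous function.
\end{lemma}

\begin{proof}
If $u(t_1,\cdot)\ge0$, then $u_-=0$ by the maximum principle. So $u$ is caloric, and positive for $t>t_1$. The case $u(t_1,\cdot)\le0$ is the same.

Now suppose that $u(t_1,\cdot)$ changes sign, being positive on the outer side. We work in the $(t,r)$ plane, below a fixed time $t$. By the maximum principle, each component of $\{u>0\}$ meets the parabolic boundary. So does each component of $\{u<\e\}$, for $\e>0$. Otherwise, up to the first time at which $u\le\e/2$ in that component, $u$ would be caloric there with boundary value $\e$, which is absurd.

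If $u(t,r)>0$, join $(t,r)$ to the lower outer corner by an arc in $\{u>0\}$, and take $\e$ smaller than the minimum of $u$ on this arc and on the outer side. A point $(t,r')$ with $r'>r$ cannot be joined to the parabolic boundary within $\{u<\e\}$, so $u(t,r')>0$. The same argument applies to negative values. Hence the zero set at time $t$ is an interval of radii.

By \eqref{eq:wet}, $\mu_+^{[t_1,t]}\ge k$ on the open set of points where $u$ passes from negative to positive values at least $k$ times. So at almost every radius the sign changes only finitely often. If the zero interval had interior, we could choose such a radius $r$ in it with $u(t_1,r)\ne0$. Then for some $s<t$ we would have, say, $u(s,r)>0$ and $u(\cdot,r)\ge0$ on $[s,t]$. In the region outside $r$ and after $s$, the solution would be nonnegative, hence caloric and positive. This is a contradiction. So there is one zero at each time, and it depends continuously on $t$ because the zero set is closed.
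\end{proof}

\section*{AI Use}

This paper was written by an AI system.

\end{document}
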